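\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hmin}{H_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Superadditivity at any number of channel uses]
{Superadditivity of the Holevo quantity at any number of channel uses and the failure of two-letter additivity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The classical capacity of a quantum channel is the limit of the Holevo quantity per use. After showing that two uses can be better than one, Hastings conjectured that additivity is restored for a channel tensored with its complex conjugate. This conjecture is disproved. More generally, for every $n$ a finite-dimensional channel is constructed whose Holevo quantity is arbitrarily small for $n$ uses and arbitrarily large for $n+1$ uses. Hence no fixed term of the limit gives any upper bound on the capacity. The control of arbitrary entangled inputs comes from a Mehler type inequality for representations of free groups, which is obtained by twisting one pairing into a positive one in several ways at once.
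\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the number of uses of a quantum channel over which the inputs have to be entangled in order to transmit classical information. All channels act between finite-dimensional spaces, and logarithms are natural.

We first recall the setting. Let $H$ be the von Neumann entropy. The Holevo quantity and the minimum output entropy of a channel $\Phi$ are
\begin{align*}
\chi(\Phi)&=\max_{\{p_i,\rho_i\}}\Big[H\Big(\sum_i p_i\Phi(\rho_i)\Big)-\sum_i p_iH(\Phi(\rho_i))\Big],\\
\Hmin(\Phi)&=\min_\rho H(\Phi(\rho)).
\end{align*}
By \cite{Hol,SW}, the classical capacity equals
\begin{equation}\label{capacity}
C(\Phi)=\lim_{m\to\infty}\frac1m\chi(\Phi^{\otimes m})=\sup_m\frac1m\chi(\Phi^{\otimes m}).
\end{equation}
The additivity conjectures for $\chi$ and $\Hmin$, which are equivalent \cite{Shor}, would have reduced this limit to its first term. Building on \cite{HW}, Hastings \cite{Has} disproved them by sending a maximally entangled state through a random channel and its complex conjugate. In the same paper he proposed the \emph{two-letter additivity conjecture}: additivity holds for all channels of the form $\cE=\Phi\otimes\overline{\Phi}$. In particular one would have
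\begin{equation}\label{twoletter}
\Hmin(\cE\otimes\cE)=2\Hmin(\cE).
\end{equation}
His reason was that entanglement among three or more inputs should be useless. For random channels, evidence in this direction is given in \cite{Mon,FN}.

The violation at two uses is by now well understood. It was increased to almost one bit in \cite{BCN}, and it was derived from Haagerup's inequality for free groups in \cite{Col}. Products of free groups were introduced in \cite{CY}, in an infinite-dimensional commuting operator setting. In \cite{ZZCW} such products give finite-dimensional violations of almost one bit at all R\'enyi orders. Very recently, unbounded violations were obtained in \cite{Wang} and, with explicit channels, in \cite{CLW}. These constructions all rest on a pair of conjugate channels and are compatible with \eqref{twoletter}. To the best of our knowledge, it has not been excluded that the second term of \eqref{capacity} always equals the capacity. For the quantum and private capacities, by contrast, no fixed number of uses suffices \cite{CEMOPS,ES}.

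This leaves three questions:
\begin{itemize}
\item \textbf{Q1:} Is the two-letter additivity conjecture true?
\item \textbf{Q2:} Is there an $n$ such that $\chi(\Phi^{\otimes n})$ determines, or at least bounds from above, the capacity of every channel?
\item \textbf{Q3:} At which numbers of uses can a large gain from entanglement first appear?
\end{itemize}
The answer to \textbf{Q1} and \textbf{Q2} is no, and the answer to \textbf{Q3} is every number from two on. We prove that for all $n\ge1$ and $\varepsilon,R>0$ there is a channel $\cN$ with
\begin{equation}\label{result}
\chi(\cN^{\otimes n})\le\varepsilon,\qquad \chi(\cN^{\otimes(n+1)})\ge R,
\end{equation}
see theorem \ref{main} and corollaries \ref{corHastings} and \ref{corHolevo}.

The sender can operate the channel as a \emph{hub} or as one of $n$ \emph{leaves}. Each output is hidden among maximally mixed decoys. Their number is chosen such that leaves alone, or a hub with fewer than $n$ leaves, give almost pure noise, whereas a hub entangled with all $n$ leaves does not. Two hubs may also cooperate, so the hub is made to work only with a small probability $w$. Two hubs then contribute at order $w^2$, and the hub with its leaves at order $w$.

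The main difficulty is to control all entangled inputs of three or more channels. Here our argument resembles a construction of Coulembier, De Bie and Sommen \cite{CDS}. The natural pairing of harmonics in superspace is indefinite, and they turn it into an inner product by twisting it with its own sign. In matrix terms, the pairing is replaced by its absolute value. They also show that one integral admits different positive twists. We apply similar twists to the maximizers of a trilinear form, for several arrangements of the variables, until the maximizers are positive for all arrangements at once. This forces them to be symmetric. The outcome is a bound on a sum of squared correlations weighted by degree, as in a Mehler kernel (theorem \ref{mehler}).

Several other ingredients have a history. Replacing a matrix by its absolute value is the basic step of reflection positivity \cite{FILS,Lieb}, and the polynomial size of the symmetric subspace is used as in \cite{CKR}. The hub and the leaves are of the type studied in \cite{Has,Col,CY}, and the collisions between commuting free groups that we exploit appear in \cite{ZZCW}. Hiding a state among decoys is the convex split method of \cite{ADJ}. Switches and erasures are used for the quantum capacity in \cite{CEMOPS}.

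Section \ref{review} collects known material on channels and free groups. Section \ref{twist} contains the twisting argument and the Mehler type inequality. In section \ref{blocks} the hub and the leaves are defined and their outputs are estimated. Section \ref{super} adds the decoys and answers \textbf{Q1}--\textbf{Q3}. Section \ref{concl} gives an overview of the estimates in a table, and the appendix lists the standard facts that are used.

\section{Quantum channels and free groups}
\label{review}

\subsection{Entropy deficit and Holevo quantity}

The maximally mixed state of any space is denoted by $\tau$. For a state $\rho$ on $\mC^d$ we define the \emph{deficit} and the normalized purity by
\[
\delta(\rho)=\log d-H(\rho),\qquad Z(\rho)=d\tr\rho^2 .
\]
Both are unchanged by unitary conjugation and by tensoring with $\tau$. For a channel with output space $\mC^d$ we put
\[
\Delta(\Phi)=\max_\rho\delta(\Phi(\rho))=\log d-\Hmin(\Phi).
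\]
Product inputs show that $\Delta(\Phi^{\otimes m})$ is non-decreasing in $m$. A channel is called \emph{real} if it has real Kraus operators, so that $\overline\Phi=\Phi$. The following extension goes back to \cite{Shor}.

\begin{lemma}\label{weyl}
For every channel $\Phi$ there is a channel $\cN$ such that $\chi(\cN^{\otimes m})=\Delta(\Phi^{\otimes m})$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $W_a$ be the $d^2$ Weyl unitaries on the output space. Add an input register with basis $|a\rangle$ and put $\cN(\rho)=\sum_aW_a\Phi(\langle a|\rho|a\rangle)W_a^*$. Every output of $\cN^{\otimes m}$ is a mixture of unitary conjugates of outputs of $\Phi^{\otimes m}$, so its entropy is at least $\Hmin(\Phi^{\otimes m})$. This gives the upper bound. It is attained by a minimizing input together with uniformly random labels $a_1,\dots,a_m$, since the average output is then $\tau$.
\end{proof}

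\subsection{Representations of free groups}

Let $k\ge4$ be even and let $G$ be the free group on $k/2$ generators. We write $S$ for the set of the $k$ generators and inverses, $|x|$ for the reduced word length, and
\[
B=\{x\in G:|x|\le2\}.
\]
There are at most $k^\ell$ words of length $\ell$. For $x\in G^N$ we put $|x|=\sum_i|x_i|$. Let $\lambda$ be the left regular representation. We use two published results.
\begin{itemize}
\item Haagerup's inequality \cite{Haa}: if $c$ is supported on the words of length $\ell$, then $\|\sum_xc_x\lambda_x\|\le(\ell+1)\|c\|_2$. Consequently $\|\sum_{x\in B}c_x\lambda_x\|\le\sqrt{14}\,\|c\|_2$.
\item Strong convergence \cite{CM}: let $\pi_p:G\to O(p)$ send the generators to independent Haar orthogonal matrices. Almost surely, $\|\pi_p(a)\|\to\|\lambda(a)\|$ as $p\to\infty$, for all $a\in\mC[G]$.
\end{itemize}

\begin{lemma}\label{reps}
For every $M\ge1$ there are representations $U^{(1)},\dots,U^{(M)}$ of $G$ by real orthogonal matrices, on finite-dimensional spaces $\cH_1,\dots,\cH_M$, such that for all complex coefficients
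\begin{align}
\Big\|\sum_{x\in B}c_xU^{(t)}_x\Big\|&\le4\|c\|_2,\qquad t=1,\dots,M,\label{one}\\
\Big\|\sum_{x\in B^M}c_x\,U^{(1)}_{x_1}\otimes\cdots\otimes U^{(M)}_{x_M}\Big\|&\le4^M\|c\|_2.\label{all}
\end{align}
\end{lemma}

\begin{proof}
Fix a strongly convergent sequence $\pi_p$. It defines a $*$-homomorphism from the reduced $C^*$-algebra of $G$ to $\prod_pM_p(\mC)/\bigoplus_pM_p(\mC)$, and this map is completely contractive. For matrices $A_x$ of a fixed size $D$ we therefore have
\begin{align*}
\limsup_p\Big\|\sum_{x\in B}A_x\otimes\pi_p(x)\Big\|
&\le\Big\|\sum_{x\in B}A_x\otimes\lambda_x\Big\|\\
&\le\Big\|\sum_{x\in B}\|A_x\|\lambda_x\Big\|
\le\sqrt{14}\Big(\sum_{x\in B}\|A_x\|^2\Big)^{1/2}.
\end{align*}
The second step is the pointwise triangle inequality in $\ell^2(G;\mC^D)$. The norms on the left are Lipschitz in $(A_x)$, uniformly in $p$, and the set $\sum\|A_x\|^2=1$ is compact. So for $p$ large enough,
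\[
\Big\|\sum_{x\in B}A_x\otimes\pi_p(x)\Big\|\le4\Big(\sum_{x\in B}\|A_x\|^2\Big)^{1/2}
\]
holds for all $A_x$ of size $D$. Choose $U^{(t)}$ successively in this way, with $D=\dim\cH_1\cdots\dim\cH_{t-1}$. Scalar coefficients give \eqref{one}, and induction on $M$ gives \eqref{all}.
\end{proof}

The indices $t$ are called \emph{sites}. For a list of sites $t_1,\dots,t_N$ and $x\in G^N$ we abbreviate $U_x=U^{(t_1)}_{x_1}\otimes\cdots\otimes U^{(t_N)}_{x_N}$. Inequality \eqref{all} concerns distinct sites only. Repeated uses of a channel produce lists with repetitions, and these are treated in the next section.

\section{Twisted pairings and a Mehler type inequality}
\label{twist}

\subsection{Mirrors and positivity}

Inner products are linear in the second argument, and $|A|=(A^*A)^{1/2}$.

\begin{lemma}\label{polar}
Let $A$ and $P$ be square matrices of the same size, with $P\ge0$. Then
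\[
\re\tr(PA)\le\tfrac12\tr(P|A|)+\tfrac12\tr(P|A^*|).
\]
If $P$ is positive definite and equality holds, then $A\ge0$.
\end{lemma}

\begin{proof}
Write $A=W|A|$ with $W$ unitary. Then $|A^*|=W|A|W^*$ and
\[
|A|+|A^*|-A-A^*=(W-1)|A|(W-1)^*\ge0 .
\]
This gives the inequality. If $P$ is positive definite, equality forces $(W-1)|A|^{1/2}=0$, so that $A=|A|$.
\end{proof}

Let $V=\mC^d$ and $q\ge2$, and label the factors of $V^{\otimes2q}=(V\otimes V)^{\otimes q}$ by $1,1',\dots,q,q'$. A tensor becomes a pairing once its indices are divided into rows and columns.

\begin{definition}
The \emph{mirrors} are the following divisions into an ordered list of rows and an ordered list of columns:
\begin{align*}
\theta_0&:\quad(1,\dots,q\mid1',\dots,q'),\\
\theta_{ij}&:\quad(i,i',l_1,\dots,l_{q-2}\mid j',j,l_1',\dots,l_{q-2}'),\qquad i<j,
\end{align*}
where $l_1<\dots<l_{q-2}$ are the labels other than $i$ and $j$. For a mirror $\theta$ and $v\in V^{\otimes2q}$, the resulting square matrix is denoted by $v^\theta$. The two \emph{twists} $v^+$ and $v^-$ of $v$ with respect to $\theta$ are defined by
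\[
(v^+)^\theta=|v^\theta|,\qquad(v^-)^\theta=|(v^\theta)^*|.
\]
\end{definition}

We have $\langle b,v\rangle=\tr((b^\theta)^*v^\theta)$ and $\|v^\pm\|=\|v\|$.

\begin{lemma}\label{mirrors}
The following statements hold.
\begin{enumerate}
\item[(i)] There is a $b\in V^{\otimes2q}$ such that $b^\theta$ is positive definite for every mirror.
\item[(ii)] If $v^\theta$ is hermitian for every mirror, then $v\in\Sym^q(V\otimes V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose finitely many positive definite matrices $P_a$ that span $M_d(\mC)$. Let $p_a\in V\otimes V$ be the vector of entries of $P_a$ and put $b=\sum_ap_a^{\otimes q}$. Since $P_a$ is hermitian,
\[
b^{\theta_0}=\sum_aP_a^{\otimes q},\qquad b^{\theta_{ij}}=\sum_ap_ap_a^*\otimes P_a^{\otimes(q-2)}.
\]
The first matrix is positive definite. The second dominates a positive multiple of $\sum_ap_ap_a^*\otimes1$, which is positive definite because the $p_a$ span $V\otimes V$.

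(ii) The matrix $v^\theta$ is hermitian exactly when exchanging the list of rows with the list of columns turns $v$ into $\overline v$. So $v$ is invariant under the composition of the exchanges for $\theta_0$ and $\theta_{ij}$. This composition swaps the pair $(i,i')$ with $(j,j')$ and fixes all other labels.
\end{proof}

Now let $(X_a)$ be a finite family of real square matrices of the same size, and put
\[
K_N=\max_{\|c\|_2=1}\Big\|\sum_{a_1,\dots,a_N}c_{a_1\dots a_N}X_{a_1}\otimes\cdots\otimes X_{a_N}\Big\|,
\]
where the coefficients are complex.

\begin{proposition}\label{KN}
One has $K_N\le K_2^{N/2}$ for all $N\ge1$.
\end{proposition}

\begin{proof}
Let $f\in V_1\otimes V_2\otimes V_3$ be the real tensor with entries $f_{a\alpha\beta}=(X_a)_{\alpha\beta}$. After regrouping the factors,
\[
K_N=\max\re\langle f^{\otimes N},v_1\otimes v_2\otimes v_3\rangle,
\]
where the maximum is over unit vectors $v_i\in V_i^{\otimes N}$. Take $N=2q$ with $q\ge2$, and let $\mathcal M$ be the compact set of maximizing triples.

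For any mirror $\theta$, the matrix $(f^{\otimes2q})^\theta=f^{\otimes q}(f^{\otimes q})^*$ is positive semidefinite. Moreover $(v_1\otimes v_2\otimes v_3)^\theta=v_1^\theta\otimes v_2^\theta\otimes v_3^\theta$, and the absolute value of a tensor product is the tensor product of the absolute values. By lemma \ref{polar}, the value of a triple $(v_i)$ is at most the average of the values of $(v_i^+)$ and $(v_i^-)$. Hence both twists of an element of $\mathcal M$ belong to $\mathcal M$.

Take $b_i\in V_i^{\otimes2q}$ as in lemma \ref{mirrors}(i), and choose $(v_i)\in\mathcal M$ maximizing $\sum_i\re\langle b_i,v_i\rangle$. For every mirror and every $i$, lemma \ref{polar} gives
\[
\re\langle b_i,v_i\rangle\le\tfrac12\langle b_i,v_i^+\rangle+\tfrac12\langle b_i,v_i^-\rangle .
\]
By the choice of $(v_i)$, none of these three inequalities is strict. So $v_i^\theta\ge0$ for every mirror, and $v_i\in\Sym^q(V_i\otimes V_i)$ by lemma \ref{mirrors}(ii).

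Expand each $v_i$ by formula \eqref{sym}. For unit vectors $\xi_i\in V_i\otimes V_i$ we have
\[
|\langle f^{\otimes2q},\xi_1^{\otimes q}\otimes\xi_2^{\otimes q}\otimes\xi_3^{\otimes q}\rangle|
=|\langle f^{\otimes2},\xi_1\otimes\xi_2\otimes\xi_3\rangle|^q\le K_2^q .
\]
It follows that $K_{2q}\le(q+1)^\gamma K_2^q$ with $\gamma=\sum_i(\dim V_i)^2$. Finally, product coefficients show that $K_{N+N'}\ge K_NK_{N'}$. For arbitrary $N$ and $m\ge2$ this yields
\[
K_N^{2m}\le K_{2Nm}\le(Nm+1)^\gamma K_2^{Nm}.
\]
Take the $2m$-th root and let $m\to\infty$.
\end{proof}

\subsection{Mehler type inequality}

We apply proposition \ref{KN} to the representations of lemma \ref{reps}.

\begin{theorem}\label{mehler}
Let $t_1,\dots,t_N$ be any list of sites, repetitions allowed, and let $\rho$ be any state on $\cH_{t_1}\otimes\cdots\otimes\cH_{t_N}$. For $1\le s\le k$ one has
\begin{equation}\label{mehlerineq}
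\sum_{x\in B^N}(ks)^{-|x|/2}\,|\tr(\rho U_x)|^2\le e^{64N/s}.
\end{equation}
\end{theorem}

\begin{proof}
The direct sum $\pi=\bigoplus_tU^{(t)}$ also satisfies \eqref{one}. Consider the real matrices $X_x=(ks)^{-|x|/4}\pi(x)$, $x\in B$. The space on which $\rho$ acts is an invariant subspace for $\pi^{\otimes N}$, viewed as a representation of $G^N$. By duality in $\ell^2(B^N)$, the left-hand side of \eqref{mehlerineq} is therefore at most $K_N^2$.

To estimate $K_2$, let $c_{xy}$ be supported on $|x|=\ell$, $|y|=\ell'$, where $\ell\ge\ell'$ and $\ell\ge1$. By \eqref{one} and the Cauchy--Schwarz inequality,
\[
\Big\|\sum_{x,y}c_{xy}\pi(x)\otimes\pi(y)\Big\|\le4\sum_y\Big(\sum_x|c_{xy}|^2\Big)^{1/2}\le4k^{\ell'/2}\|c\|_2 .
\]
Since $1\le s\le k$, this gives
\[
\Big\|\sum_{x,y}c_{xy}X_x\otimes X_y\Big\|^2\le16\,s^{-(\ell+\ell')/2}k^{-(\ell-\ell')/2}\|c\|_2^2\le\frac{16}{s}\|c\|_2^2 .
\]
By symmetry the final bound holds for all eight pairs $(\ell,\ell')\ne(0,0)$. The pair $(0,0)$ has constant $1$. Another application of Cauchy--Schwarz gives $K_2^2\le1+128/s$, and proposition \ref{KN} yields $K_N^2\le(1+128/s)^{N/2}\le e^{64N/s}$.
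\end{proof}

\section{Channels related to products of free groups}
\label{blocks}

\subsection{The hub and the leaves}

For a list of $N$ sites and a finite non-empty set $I\subset G^N$, define
\[
\Psi_I(\rho)=\frac1{|I|}\sum_{g,h\in I}\tr(U_g\rho U_h^*)\,|g\rangle\langle h| .
\]
This is a real channel, with Stinespring isometry $\xi\mapsto|I|^{-1/2}\sum_g|g\rangle\otimes U_g\xi$. Directly from the definition,
\begin{equation}\label{purity}
Z(\Psi_I(\rho))=\sum_x\omega_I(x)|\tr(\rho U_x)|^2,\qquad
\omega_I(x)=\frac{\#\{h\in I:hx\in I\}}{|I|}.
\end{equation}
The weights satisfy $\sum_x\omega_I(x)=|I|$. Moreover $\Psi_I\otimes\Psi_{I'}=\Psi_{I\times I'}$ and $\omega_{I\times I'}(x,x')=\omega_I(x)\omega_{I'}(x')$.

For integers $1\le u\le T$, let $J_u\subset G^T$ consist of the tuples with exactly $u$ entries in $S$ and all other entries equal to the identity $e$.

\begin{lemma}\label{weights}
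If $\omega_{J_u}(x)\ne0$, then $x\in B^T$, the length $|x|$ is even, and
\[
\omega_{J_u}(x)\le k^{-|x|/2}.
\]
For $u=1$ one has in addition $|x|\le2$ and $\omega_{J_1}(x)\le2(kT)^{-|x|/2}$.
\end{lemma}

\begin{proof}
Suppose that $h$ and $g=hx$ lie in $J_u$. Then $x_t=h_t^{-1}g_t\in B$. If $|x_t|=2$, both $h_t$ and $g_t$ lie in $S$. If $|x_t|=1$, exactly one of them does, and the two alternatives occur equally often because $g$ and $h$ have supports of the same size. So the supports of $h$ and $x$ meet in exactly $|x|/2$ positions. At each of these, $h_t$ is the inverse of the first letter of $x_t$.

For uniformly random $h\in J_u$, conditionally on its support, the non-trivial entries are independent and uniform in $S$. The event $hx\in J_u$ thus has probability at most $k^{-|x|/2}$. If $u=1$ and $x\ne e$, then $|x|=2$ and at most two of the $kT$ elements $h$ qualify.
\end{proof}

From now on $n\ge1$ is fixed. Choose an integer $u$, depending only on $n$, with
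\begin{equation}\label{choiceu}
\tfrac34\log u\ge(n-1)\log(4n)+134n .
\end{equation}
For an integer $r\ge1$, which will be taken large at the end, put
\begin{equation}\label{parameters}
T=4nu,\qquad M=nrT,\qquad k=16^MT^{nr}.
\end{equation}
Fix representations as in lemma \ref{reps} for these $k$ and $M$. Divide the $M$ sites into $nr$ \emph{blocks} of $T$ sites each, and divide the blocks into $n$ groups of $r$ blocks each.

\begin{definition}
The \emph{hub} $\Psi_0$ is the channel $\Psi_I$ on all $M$ sites, with $I=(J_u)^{nr}$. For $\nu=1,\dots,n$, the \emph{leaf} $\Psi_\nu$ is the channel $\Psi_I$ on the $rT$ sites of group $\nu$, with $I=(J_1)^r$. In both cases there is one factor for each block. The input space of $\Psi_\nu$ is denoted by $\cK_\nu$.
\end{definition}

Note that $\cK_0\cong\cK_1\otimes\cdots\otimes\cK_n$.

\subsection{Purity of the outputs}

In the next proposition the same leaf may occur several times, and the input is an arbitrary joint state.

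\begin{proposition}\label{upper}
Let $\sigma$ be an output of a tensor product of channels taken from $\Psi_0,\dots,\Psi_n$.
\begin{enumerate}
\item[(i)] For $j$ leaves and no hub, $Z(\sigma)\le e^{65jr}$.
\item[(ii)] For one hub and $0\le j\le n$ leaves, $Z(\sigma)\le2T^{jr}e^{65jr+64nr}$.
\item[(iii)] For any product of at most $n$ channels, $Z(\sigma)\le e^{64nM}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \eqref{purity} and lemma \ref{weights} throughout. The weight $\omega'$ of a product of $j$ leaves satisfies
\begin{equation}\label{leafweight}
\omega'(z)\le2^{jr}(kT)^{-|z|/2},\qquad\sum_z\omega'(z)=(kT)^{jr}.
\end{equation}
These leaves have $jrT$ sites, counted with repetition. Theorem \ref{mehler} with $s=T$ gives $Z(\sigma)\le2^{jr}e^{64jr}$, which proves (i).

For (ii), let $\omega_0$ be the weight of the hub and $\rho$ the input. Then
\[
Z(\sigma)=\sum_{y,z}\omega_0(y)\omega'(z)\,|\tr(\rho\,(U_y\otimes U_z))|^2 .
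\]
We split this sum according to the length of $y$. If $|y|\le2jr$, then
\[
\omega_0(y)\omega'(z)\le(2T)^{jr}(kT)^{-(|y|+|z|)/2}.
\]
There are $(n+j)rT$ sites in the list. By theorem \ref{mehler} with $s=T$, these terms contribute at most $(2T)^{jr}e^{64(n+j)r}\le T^{jr}e^{65jr+64nr}$.

In the remaining non-zero terms $|y|\ge2jr+2$, so $\omega_0(y)\le k^{-jr-1}$. For fixed $z$, the functional $A\mapsto\tr(\rho\,(A\otimes U_z))$ has norm at most one. The sites of the hub are distinct, so \eqref{all} implies
\[
\sum_{y\in B^M}|\tr(\rho\,(U_y\otimes U_z))|^2\le16^M .
\]
By \eqref{leafweight} and \eqref{parameters}, these terms contribute at most $k^{-jr-1}(kT)^{jr}16^M\le1$. This proves (ii).

In case (iii) the weight of $x$ is at most $k^{-|x|/2}$ and the list has at most $nM$ sites. Apply theorem \ref{mehler} with $s=1$.
\end{proof}

\subsection{An entangled input}

\begin{proposition}\label{lower}
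The channel $\Psi_0\otimes\Psi_1\otimes\cdots\otimes\Psi_n$ has an output $\sigma$ with
\[
\delta(\sigma)\ge\big(n-\tfrac14\big)r\log u .
\]
\end{proposition}

\begin{proof}
Take as input the standard maximally entangled vector $\Omega$ between $\cK_0$ and $\cK_1\otimes\cdots\otimes\cK_n$. The representations are real orthogonal, so
\[
(U_g\otimes U_h)\Omega=(U_{gh^{-1}}\otimes1)\Omega .
\]
Let $g\in(J_u)^{nr}$ and $h\in(J_1)^{nr}$ be independent and uniform. In the Stinespring dilation, the state of the environment is the average of the projections on these vectors. It has the same entropy as $\sigma$. By \eqref{mixing}, $H(\sigma)$ is thus at most the Shannon entropy of $gh^{-1}$. The logarithm of the output dimension is the Shannon entropy of $(g,h)$. Hence
\[
\delta(\sigma)\ge H(g,h\mid gh^{-1}).
\]

The right-hand side is a sum over the $nr$ blocks. Each term is the expected logarithm of the number of pairs in $J_u\times J_1$ with the same quotient as the chosen pair. With probability $1-u/T=1-1/(4n)$, the supports of $g$ and $h$ in the block are disjoint. The quotient then lies in $J_{u+1}$. Since $S=S^{-1}$, any one of its $u+1$ non-trivial entries can be attributed to $h$. So each block contributes at least $(1-1/(4n))\log(u+1)$.
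\end{proof}

\section{Superadditivity at a prescribed number of uses}
\label{super}

\subsection{Decoys}

For an operator $A$ on $\mC^d$ and $1\le l\le L$, put $A^{[l]}=\tau^{\otimes(l-1)}\otimes A\otimes\tau^{\otimes(L-l)}$. The real channel
\[
\cD_L(A)=\frac1L\sum_{l=1}^LA^{[l]}
\]
places its input at a random position among $L-1$ maximally mixed decoys. Inequality \eqref{split} below is a multipartite form of the convex split lemma of \cite{ADJ}.

\begin{lemma}\label{decoy}
Let $\sigma$ be a state on $m$ systems, with marginals $\sigma_Q$ for $Q\subset\{1,\dots,m\}$, and let $\widehat\sigma=(\cD_{L_1}\otimes\cdots\otimes\cD_{L_m})(\sigma)$. Then
\begin{gather}
\delta(\sigma)-\sum_{i=1}^m\log L_i\le\delta(\widehat\sigma)\le\delta(\sigma),\label{cost}\\
\delta(\widehat\sigma)\le\sum_{Q\ne\emptyset}\frac{Z(\sigma_Q)}{\prod_{i\in Q}L_i}.\label{split}
\end{gather}
\end{lemma}

\begin{proof}
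The state $\widehat\sigma$ is the uniform mixture of $\prod_iL_i$ states, each with deficit $\delta(\sigma)$. So \eqref{cost} follows from \eqref{mixing}.

For a single system, $d^L\tr(A^{[l]}A'^{[l']})$ equals $d\tr(AA')$ if $l=l'$, and $\tr A\tr A'$ otherwise. By bilinearity, the term of $Z(\widehat\sigma)$ belonging to two lists of positions $(l_i)$ and $(l_i')$ is $Z(\sigma_Q)$, where $Q=\{i:l_i=l_i'\}$ and $Z(\sigma_\emptyset)=1$. Averaging over both lists gives
\[
Z(\widehat\sigma)=\sum_QZ(\sigma_Q)\prod_{i\in Q}\frac1{L_i}\prod_{i\notin Q}\Big(1-\frac1{L_i}\Big).
\]
Now \eqref{split} follows from $\delta\le\log Z\le Z-1$, see \eqref{renyi}.
\end{proof}

We attach decoys to the hub and the leaves by setting $\Phi_\nu=\cD_{L_\nu}\circ\Psi_\nu$, where
\[
L_0=\big\lceil T^{(n-1)r}e^{65nr}\big\rceil,\qquad L_1=\dots=L_n=\big\lceil e^{66r}\big\rceil .
\]

\begin{lemma}\label{threshold}
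The channels $\Phi_0,\dots,\Phi_n$ have the following properties.
\begin{enumerate}
\item[(i)] A product of at most $n$ of them, repetitions allowed, in which $\Phi_0$ occurs at most once, satisfies $\Delta\le2^{n+1}e^{-r}$.
\item[(ii)] Every product of at most $n$ of them satisfies $\Delta\le64n^2Tr$.
\item[(iii)] One has $\Delta(\Phi_0\otimes\Phi_1\otimes\cdots\otimes\Phi_n)\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\sigma$ be the output before the decoys are added. Each marginal $\sigma_Q$ is an output of the corresponding product of channels $\Psi_\nu$, so proposition \ref{upper} applies to every term of \eqref{split}. If $Q$ consists of $j\ge1$ leaves, the term is at most $e^{-jr}$. If $Q$ consists of the hub and $j$ leaves, then $j\le n-1$ and the term is at most
\[
2T^{(j-n+1)r}e^{-(j+n)r}\le2e^{-r}.
\]
There are fewer than $2^n$ terms.

(ii) Combine the upper bound in \eqref{cost} with \eqref{renyi} and proposition \ref{upper}(iii).

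(iii) Since $\log\lceil a\rceil\le\log a+1$ for $a\ge1$, and $n+1\le2nr$, we have
\[
\sum_{\nu=0}^n\log L_\nu\le r\big((n-1)\log(4nu)+133n\big).
\]
By proposition \ref{lower} and the lower bound in \eqref{cost}, some output has deficit at least
\[
r\big(\tfrac34\log u-(n-1)\log(4n)-133n\big).
\]
By \eqref{choiceu} this is at least $nr$.
\end{proof}

\subsection{The channel and its capacity}

It remains to merge the hub and the leaves into one channel and to suppress the contribution of two or more hubs.

\begin{theorem}\label{main}
For every $n\ge1$ and all $\varepsilon,R>0$ there is a real channel $\Phi$, with some finite output dimension $d$, such that
\[
\Hmin(\Phi^{\otimes n})\ge n\log d-\varepsilon,\qquad
\Hmin(\Phi^{\otimes(n+1)})\le(n+1)\log d-R .
\]
\end{theorem}

\begin{proof}
The output space of $\Phi$ is the tensor product of the output spaces of $\Phi_0,\dots,\Phi_n$. Let $\Phi_\nu'$ be the channel that produces the output of $\Phi_\nu$ in factor $\nu$ and $\tau$ in all other factors. The input space of $\Phi$ is $\cK_0\oplus\cdots\oplus\cK_n$. Writing $\rho_\nu$ for the diagonal blocks of the input $\rho$, define
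\[
\Phi(\rho)=w\,\Phi_0'(\rho_0)+(1-w)\tr(\rho_0)\,\tau+\sum_{\nu=1}^n\Phi_\nu'(\rho_\nu),\qquad w=r^{-2/3}.
\]
This is a real channel.

Consider first $n$ uses. The output depends only on the diagonal blocks $\cK_{\nu_1}\otimes\cdots\otimes\cK_{\nu_n}$ of the input. By convexity of $\delta$, we may assume that the input is supported in one such block. Call each use with $\nu_i=0$ \emph{active} with probability $w$, independently of the others. The output is the mixture over the resulting patterns. For a given pattern, the inactive hubs discard their input. Up to maximally mixed factors, the state is then an output of a product of at most $n$ channels $\Phi_\nu$, with one factor $\Phi_0$ for each active hub. The probability of two or more active hubs is at most $\binom n2w^2$. Convexity and lemma \ref{threshold}(i),(ii) give
\begin{equation}\label{final1}
\Delta(\Phi^{\otimes n})\le2^{n+1}e^{-r}+\binom n2w^2\cdot64n^2Tr\le2^{n+1}e^{-r}+32n^4Tr^{-1/3}.
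\end{equation}

For $n+1$ uses, take an input in $\cK_0\otimes\cK_1\otimes\cdots\otimes\cK_n$ that realizes lemma \ref{threshold}(iii). The output has the form $w\sigma+(1-w)\tau$ with $\delta(\sigma)\ge r$. By \eqref{mixing},
\begin{equation}\label{final2}
\Delta(\Phi^{\otimes(n+1)})\ge wr-\log2=r^{1/3}-\log2 .
\end{equation}
The number $T$ depends only on $n$. For $r$ large, the right-hand side of \eqref{final1} is below $\varepsilon$ and that of \eqref{final2} exceeds $R$.
\end{proof}

The first consequence answers \textbf{Q1}.

\begin{corollary}\label{corHastings}
The two-letter additivity conjecture is false. For every $R>0$ there is a channel of the form $\cE=\Phi\otimes\overline\Phi$ with
\[
\Hmin(\cE\otimes\cE)\le2\Hmin(\cE)-R .
\]
\end{corollary}

\begin{proof}
Apply theorem \ref{main} with $n=2$, $\varepsilon=1$ and $R+2$ in place of $R$. Since $\Phi$ is real, $\cE=\Phi^{\otimes2}$, and
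\[
2\Hmin(\cE)-\Hmin(\cE\otimes\cE)=\Delta(\Phi^{\otimes4})-2\Delta(\Phi^{\otimes2})\ge\Delta(\Phi^{\otimes3})-2\ge R .\qedhere
\]
\end{proof}

The second consequence answers \textbf{Q2} and \textbf{Q3}.

\begin{corollary}\label{corHolevo}
For every $n\ge1$ and all $\varepsilon,R>0$ there is a channel $\cN$ with
\[
\chi(\cN^{\otimes m})\le\varepsilon\quad\mbox{for all }m\le n,\qquad
C(\cN)\ge\frac{\chi(\cN^{\otimes(n+1)})}{n+1}\ge R .
\]
In particular \eqref{result} holds.
\end{corollary}

\begin{proof}
Apply theorem \ref{main} with $(n+1)R$ in place of $R$. Then use lemma \ref{weyl}, the monotonicity of $\Delta(\Phi^{\otimes m})$ in $m$, and formula \eqref{capacity}.
\end{proof}

\section{Conclusions and summary}
\label{concl}

The limit in \eqref{capacity} cannot be cut off at a number of uses that is independent of the channel. This remains so if any fixed additive and multiplicative errors are allowed. Table \ref{summary} shows where each estimate enters. Its first three rows cover everything that can happen in $n$ uses, and the last row requires $n+1$ uses.

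\begin{table}[ht]
\caption{Deficits of the possible configurations, for fixed $n$}
\label{summary}
\begin{center}
\begin{tabular}{l||c|c|c}
Active channels & Deficit & Probability & Contribution\\ \hline\hline
at most $n$ leaves & $O(e^{-r})$ & $\le1$ & $O(e^{-r})$\\
one hub, at most $n-1$ leaves & $O(e^{-r})$ & $\le1$ & $O(e^{-r})$\\
two or more hubs & $O(r)$ & $O(w^2)$ & $O(r^{-1/3})$\\ \hline
one hub and all $n$ leaves & $\ge r$ & $w$ & $\ge r^{1/3}-\log2$
\end{tabular}
\end{center}
\end{table}

Some questions remain. The channel depends on $n$, and we do not show that there is a single channel for which the supremum in \eqref{capacity} is never attained. The dimensions are very large and lemma \ref{reps} is not explicit, so it would be interesting to know how many uses can be needed in a given dimension. Finally, the results concern formula \eqref{capacity} only. They do not decide whether the classical capacity can be computed by other means.

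\section{Appendix}

For a state $\rho$ with eigenvalues $p_i$, concavity of the logarithm gives $-H(\rho)=\sum_ip_i\log p_i\le\log\sum_ip_i^2$. Hence
\begin{equation}\label{renyi}
0\le\delta(\rho)\le\log Z(\rho).
\end{equation}

For states $\rho_i$ and a probability vector $p$ with Shannon entropy $H(p)$ one has (see \cite[Chapter 11]{NC})
\begin{equation}\label{mixing}
\sum_ip_iH(\rho_i)\le H\Big(\sum_ip_i\rho_i\Big)\le\sum_ip_iH(\rho_i)+H(p).
\end{equation}
So $\delta$ is convex, and the deficit of a mixture is at least the average deficit minus $H(p)$.

Let $E$ be a finite-dimensional complex Hilbert space. The space $\Sym^q(E)$ has dimension $D_q\le(q+1)^{\dim E}$ and is irreducible under the unitary group of $E$. By Schur's lemma, every $v\in\Sym^q(E)$ satisfies
\begin{equation}\label{sym}
v=D_q\int\langle\xi^{\otimes q},v\rangle\,\xi^{\otimes q}\,d\xi,
\end{equation}
where $d\xi$ is the invariant probability measure on the unit sphere of $E$.

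\end{document}
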